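# The diffusion coefficient of the periodic Lorentz gas is nowhere $C^2$ in the shape of the scatterers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Transport coefficients of smooth uniformly hyperbolic systems depend smoothly on parameters. For dispersing billiards, simulations have long suggested otherwise, and Chernov and Dolgopyat pointed out that a proof was missing. This paper gives one. We show that the diffusion coefficient of the planar finite-horizon Lorentz gas is not $C^{1+\alpha}$, for any $\alpha>7/8$, on any open set of smooth tables. Along a generic smooth one-parameter family of tables, it is $C^2$ on no interval. The proof uses a decomposition on finite billiard orbits that resembles the space-split decomposition of Chandramoorthy and Wang. To second order, our decomposition leaves only one non-smooth contribution, which comes from orbits that nearly graze a scatterer. We isolate the part of it that is produced by a trajectory with three tangencies and bound that part from below.

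## 1. Introduction

A transport coefficient of a deterministic system is an infinite sum of time correlations. In smooth uniformly hyperbolic families, such sums and the underlying invariant measures vary smoothly with the parameter [17, 12]. The periodic Lorentz gas, in which a particle moves freely between convex scatterers, is the basic mechanical model of diffusion [4]. It is uniformly hyperbolic, but it is not structurally stable: when a scatterer moves, orbits are created and destroyed at grazing collisions.

Numerical studies find that its transport coefficients depend irregularly on parameters [3, 14]. Proving this is difficult. Individual correlations have singularities that are easy to find, but the infinitely many remaining terms are also irregular and could cancel them.

The purpose of this paper is to rule out such a cancellation. Our first step is similar in spirit to the S3 algorithm of Chandramoorthy and Wang [6]. They split a perturbation into a part with a bounded tangent response and a part along unstable curves. They integrate the second part by parts, so that the derivative falls on a density. We carry out a related splitting on finite billiard orbits, where it stays bounded even at grazing collisions, and then study the boundary terms it leaves.

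## 2. Prior work on the regularity of transport coefficients

The closest work is Chapter 5 of Chernov and Dolgopyat [7]. They prove that the diffusion matrix is log-Lipschitz in the position of a scatterer. They also use integration by parts, and they identify integrals of past and future observables over singularity curves as the critical terms. In their Section 5.1 they record that non-smoothness is supported by experiments but has not been established analytically. Demers and Zhang [10] prove Hölder continuity under general deformations.

Differentiability at the unperturbed system is known for a small external field [8] and for a small hole [5]. Wormell [19] relates the response of piecewise hyperbolic maps to the mixing of measures on singularity curves. Rigorous non-differentiability is known for piecewise expanding interval maps [1, 13]. We know of no earlier upper bound on the regularity of the diffusion coefficient within the class of finite-horizon Lorentz gases.

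Several of our tools are borrowed. The direction coordinates are those of the generating function of Bialy and Mironov [2], and (5.1) is a form of Hill's formula [15]. The use of multijet transversality for billiards follows Petkov and Stoyanov [16]. Lemma 6 plays the role of the Bolker condition in integral geometry.

Section 3 fixes the setting and Section 4 states the results. Section 5 derives a local expansion of the correlations. Section 6 constructs the trajectory with three tangencies. Sections 7 and 8 prove the two theorems, and Section 9 discusses what remains open.

## 3. Preliminaries and problem setup

### 3.1 Tables and the diffusion coefficient

Fix a lattice in $\mathbb C$, and let $S$ be a finite disjoint union of circles $\mathbb R/2\pi\mathbb Z$. A function $Q\in C^\infty(S)$ with $Q+Q''>0$ gives the support functions of finitely many convex bodies. The boundary point with outer normal $e^{i\beta}$ is
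$$q(\beta)=(Q(\beta)+iQ'(\beta))e^{i\beta}.$$
The *scatterers* are the lattice translates of these bodies. We call $Q$ a *table* if they are disjoint and every line meets the interior of one of them. Tables form an open set $\mathcal Q\subset C^\infty(S)$. The least distance between scatterers is $\tau_{\min}$.

The collision map $T$ acts on $M=S\times[-\pi/2,\pi/2]$. It preserves $dm=(Q+Q'')\cos\varphi\,d\beta\,d\varphi$, whose normalization we call $\mu$. Time reversal is $\iota(\beta,\varphi)=(\beta,-\varphi)$.

Fix a unit vector $e$. Let $A(x)$ be the $e$-component of the lattice displacement during the flight leaving $x$. Then $\mu(A)=0$. The diffusion coefficient in direction $e$ is given by the Green–Kubo formula [4, 9]:
$$D_e=\frac{\mathcal D}{4\pi\,\mathrm{area}(Q)},\qquad \mathcal D=C_0+2\sum_{n\ge1}C_n,\qquad C_n=\int A\cdot A\circ T^n\,dm .$$
Here $\mathrm{area}(Q)$ is the free area per cell. It is a polynomial in $Q$, so it suffices to study $\mathcal D$.

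### 3.2 Tangent dynamics in direction coordinates

Given a list of scatterers, let $\theta_j$ be the direction of the flight from collision $j$ to collision $j+1$. With suitable real lifts, the reflection law reads
$$\varphi_j=\tfrac12(\theta_j-\theta_{j-1}+\pi),\qquad \beta_j=\theta_j-\varphi_j .$$
So the collision point $q_j$ is a function of $(\theta_{j-1},\theta_j)$. The equations of motion are
$$F_j:=\operatorname{Im}\big(e^{-i\theta_j}(q_j-q_{j+1})\big)=0 .$$

A *segment* is a finite or infinite solution, modulo the lattice, with $\cos\varphi_j\ge0$ and positive flight lengths $\tau_j=\operatorname{Re}(e^{-i\theta_j}(q_{j+1}-q_j))$. Its flights may cross other scatterers. It is *real* if they meet no interiors. A segment with $n$ flights has *boundary directions* $\theta_{-1}$ and $\theta_n$.

Put $b_j=\frac12(Q+Q'')(\beta_j)\cos\varphi_j$. Differentiation gives
$$dF_j=b_j\,d\theta_{j-1}+(\tau_j+b_j+b_{j+1})\,d\theta_j+b_{j+1}\,d\theta_{j+1}. \tag{3.1}$$
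Let $H$ be this symmetric tridiagonal matrix, with the boundary directions held fixed. It is diagonally dominant by the margin $\tau_{\min}$. Hence, for some $\lambda<1$,
$$\|H^{-1}\|_{\ell^\infty}\le\tau_{\min}^{-1},\qquad |(H^{-1})_{jk}|\le C\lambda^{|j-k|}. \tag{3.2}$$

Equation (3.1) also gives the usual cone property. Suppose $dF_j=0$, $d\theta_j\neq 0$ and $|d\theta_{j-1}|\le|d\theta_j|$. Then
$$d\theta_j\,d\theta_{j+1}<0,\qquad |d\theta_j|\le\min(\lambda,Cb_{j+1})\,|d\theta_{j+1}|. \tag{3.3}$$
In that case $|d\beta_{j+1}|$ and $|d\varphi_{j+1}|$ are comparable to $|d\theta_{j+1}|$.

On segments with a given list, $m$ equals $b_j\,d\theta_{j-1}d\theta_j$ for every $j$. It also equals the standard measure on the oriented line of any one flight.

### 3.3 Gaps

Suppose flight $j$ passes close to a scatterer other than the two it joins. Let $q$ be the nearby boundary point whose normal $e^{iy}$ is perpendicular to the flight. We call $y\in S$ the *foot* and
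$$G=\operatorname{Re}\big(e^{-iy}(q_j-q)\big)$$
the *gap*. It is negative when the flight crosses the scatterer. We only consider gaps below a small fixed threshold in absolute value.

Let $l\ge\tau_{\min}/2$ be the distance along the flight from $q_j$ to the foot. In a fixed table,
$$dG=\pm\big(b_j\,d\theta_{j-1}+(b_j+l)\,d\theta_j\big), \tag{3.4}$$
where the sign depends on the side on which the scatterer lies.

A *marked segment* has one distinguished gap and is real except possibly there. The rays leaving the points $q(y)+Ge^{iy}$ in direction $y+\pi/2$, with $G$ fixed, form a *fan*, and so do the opposite rays. Fans satisfy (3.3), and we measure them by $dy$. On marked segments, $dm=dy\,dG$.

### 3.4 Statistical properties

We use four known facts. Unstable curves are understood to lie in the standard unstable cones and to have uniformly bounded curvature. A curve is *homogeneous* if it crosses none of the lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$. The homogeneous components of $T^nV$ are obtained by cutting at these lines and at the singularities at every step. Below, $\vartheta<1$.

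**(F1)** $|C_n|\le C\vartheta^n$, locally uniformly in the table [7, 10]. In particular $D_e$ is continuous.

**(F2)** Let $V$ be a homogeneous unstable curve. Then $T^{-n}$ has bounded distortion on each homogeneous component of $T^nV$. If a set meets each component in length at most $\rho$, its preimage in $V$ has length at most $C\rho$. The constants are locally uniform in the table ([9, Ch. 5], [10, §3]).

**(F3)** Let $V$ be a homogeneous unstable curve of length at least $\epsilon_0$, and let $f$ be Lipschitz on $V$. If $B$ is Lipschitz on $M$, then [9, Ch. 7]
$$\Big|\int_V f\,B\circ T^n-\mu(B)\int_Vf\Big|\le C(\epsilon_0)\|f\|_{\rm Lip}\|B\|_{\rm Lip}\,\vartheta^n .$$
The same holds for $B=A$, with a constant in place of $\|B\|_{\rm Lip}$.

**(F4)** Under normalized length on such a curve, $n^{-1/2}\sum_{j<n}A\circ T^j$ converges in law to a nondegenerate Gaussian [4, 11].

## 4. Main results: failure of second-order response

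The first result shows that non-smoothness occurs near every table, and that finitely many smooth parameters detect it.

**Theorem 1.** *Every nonempty open subset of $\mathcal Q$ contains a table $Q_*$ for which there is a finite-dimensional subspace $\mathcal V\subset C^\infty(S)$ with the following property. For every $e$ and every $\alpha>7/8$, the function $w\mapsto D_e(Q_*+w)$ is not $C^{1+\alpha}$ on any neighborhood of $0$ in $\mathcal V$.*

The second result concerns a single parameter.

**Theorem 2.** *Fix $e$. For a residual set of families $c\in C^\infty([0,1],\mathcal Q)$, the function $D_e\circ c$ is not $C^{1+\alpha}$ on any subinterval, for any $\alpha>7/8$.*

By the Einstein relation [8], both statements also hold for the zero-field conductivity of the thermostatted Lorentz gas.

## 5. Derivation of a local expansion

In this section, tables range over a small neighborhood in a finite-dimensional affine space with direction $\mathcal V$.

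### 5.1 Regularizing the tangent solution

We perturb the table while holding both boundary directions fixed. The initial point then slides along the curve $\theta_{-1}=\text{const}$, which the dynamics expands, and the tangent solution $-H^{-1}\partial_wF$ stays bounded. This is analogous to the splitting in [6]. The derivative of $\log\varrho$ below corresponds to the term that [6] obtains by integration by parts.

For a finite segment put $Y=\sum_j1/\cos\varphi_j$.

**Lemma 1.** *For $|w|\le c/Y$, a segment $\sigma$ of $Q$ has a unique nearby continuation $\sigma_w$ in $Q+w$ with the same list and boundary directions. The map $\sigma\mapsto\sigma_w$ is injective. The first two $w$-derivatives of all directions and gaps are bounded independently of the length. The density of $m$ in the coordinates $(\theta_{-1},\theta_n)$ is*
$$\varrho=\frac{b_0\cdots b_n}{\det H},\qquad\text{and}\qquad|\partial_w^k\log\varrho|\le CY^k\quad(k=1,2). \tag{5.1}$$

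*Proof.* Apply the implicit function theorem in $\ell^\infty$, using (3.2). Local uniqueness gives injectivity. For small $c$, each $\cos\varphi_j$ changes by a factor close to $1$. Cramer's rule gives $|\partial\theta_0/\partial\theta_n|=b_1\cdots b_n/\det H$, hence the formula for $\varrho$. The first two derivatives of $\log\det H$ are traces of size $O(n)$, and $n\le Y$. ∎

### 5.2 The gradient of a gap

For a marked segment $\sigma$, finite or infinite, let $g_\sigma(v)$ be the derivative of its marked gap in the direction $v\in C^\infty(S)$, computed with $\dot\theta=-H^{-1}\partial_vF$. This is defined even if some listed collisions are tangential.

**Lemma 2.** *Let the marked flight be flight $0$, with foot $y$. Then*
$$g_\sigma(v)=-v(y)+\sum_k\big(a_kv(\beta_k)+a_k'v'(\beta_k)\big),\qquad |a_k|+|a_k'|\le C\lambda^{|k|}. \tag{5.2}$$

1. *At a transversal collision, $a_k'=0$ implies $a_k=0$.*
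2. *At the first tangential collision on either side, $a_k'=0$ and $0<|a_k|<1$.*
3. *The coefficients beyond collision $k$ have total size $O(\cos\varphi_k)$.*

*Proof.* Take the sign $+$ in (3.4); the other case is symmetric. Let $u$ solve $Hu=b_0\mathbf e_{-1}+(b_0+l)\mathbf e_0$, with $u=0$ at boundary directions. Give flight $j\ne0$ the weight $u_j$. Give flight $0$ the weight $u_0-1$ before the foot and $u_0$ after it.

At fixed directions, $q_k$ varies by $(v+iv')(\beta_k)e^{i\beta_k}$. Collecting terms gives (5.2) with
$$a_k=(u^+-u^-)\sin\varphi_k,\qquad a_k'=-(u^++u^-)\cos\varphi_k,$$
where $u^-$ and $u^+$ are the weights before and after collision $k$.

For $k\ge1$, elimination in (3.1) gives $u_k=-r_ku_{k-1}$, where
$$r_k=\frac{b_k}{\tau_k+b_k+b_{k+1}(1-r_{k+1})}\in[0,\lambda]$$
and $r_k=0$ at an end of the segment. The past is symmetric. Row $0$ then says that a positive combination of $u_0-1$ and $u_0$ vanishes, so $0<u_0<1$. All the assertions follow. ∎

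A functional of the form (5.2) determines its total coefficients of $v(\beta)$ and $v'(\beta)$ at each $\beta$. Indeed, if it vanishes, testing with $\epsilon\psi((\cdot-\beta)/\epsilon)$ shows that all coefficients of $v'$ vanish, and what is left is a measure. We call this pair of coefficients the *component* at $\beta$.

Consider a sequence of marked segments in converging tables, with marked gaps tending to zero. It has a subsequence that converges flight by flight to a marked segment with zero gap. By (3.2), $g_\sigma(v)$ converges along this subsequence. We refer to this as *compactness*.

### 5.3 Nearly singular segments

**Lemma 3.** *In a fan, or on a fixed homogeneous unstable curve, each of the following events has measure at most $C\rho$, uniformly in $j$:*

- *flight $j$ has a gap at most $\rho$, other than the initial one;*
- *$\cos\varphi_j\le\rho$;*
- *$\beta_j$ is within $\rho$ of a given point.*

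*Proof.* By (3.3) and (3.4), each event meets an unstable curve in length $O(\rho)$. For gaps, this is because a point with a small gap has a neighborhood of fixed size on which $|dG/d\theta_j|\ge c$. Thus (F2) proves the claim for homogeneous curves.

The first collisions of a fan form boundedly many unstable curves, whose curvature is bounded by (3.1). By (3.3), the density of $dy$ on these curves is $O(k^{-2})$ in the $k$th homogeneity strip. Apply (F2) in each strip and sum over $k$. On the initial flight, (3.4) applies directly. ∎

### 5.4 Expansion of the correlations

Write $A_j$ for the value of $A$ on flight $j$. The notation $\tilde O(x)$ means $O(x|\log x|^C)$.

**Proposition 4.** *Let $\delta$ be small, let $n=O(|\log\delta|)$, and let $\rho$ be a sufficiently large constant multiple of $\delta$. Let $\mathcal S_n$ be the set of marked segments of $Q$ with flights $0,\dots,n$ and marked gap $|G|\le\rho$. There is an affine function $L_n$ such that, for $|w|\le\delta$,*
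$$C_n(Q+w)=L_n(w)+\int_{\mathcal S_n}A_0A_n\,\mathbf 1\{G+g_\sigma(w)>0\}\,dm+\tilde O(\delta^2). \tag{5.3}$$

*Proof.* Let $\mathcal R$ consist of the real segments of $Q$ with $Y\le1/\rho$ and all gaps larger than $\rho$. Let $\mathcal S'\subset\mathcal S_n$ be defined by $Y\le1/\rho$ and all unmarked gaps larger than $\rho$. Lemma 3 and the bound $m\{\cos\varphi\le x\}\le Cx^2$ give
$$m(\mathcal S_n\setminus\mathcal S')=\tilde O(\delta^2),\qquad \delta^2\!\int_{\mathcal R}Y^2dm=\tilde O(\delta^2),\qquad \int_{\mathcal S'}Y\,dm=\tilde O(\delta).$$

The continuation of a segment in $\mathcal R$ is real. The continuation of a segment in $\mathcal S'$ is real exactly when its marked gap is nonnegative.

Conversely, continuing backwards shows that we obtain in this way every real segment of $Q+w$ with $Y\le1/(2\rho)$ and at most one gap below $2\rho$. The other real segments have measure $\tilde O(\delta^2)$, by the same estimates.

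The product $A_0A_n$ depends only on the list. With $J_w=\varrho(\sigma_w)/\varrho(\sigma)$, we therefore have
$$C_n(Q+w)=\int_{\mathcal R}A_0A_nJ_w\,dm+\int_{\mathcal S'}A_0A_nJ_w\mathbf 1\{G(\sigma_w)>0\}\,dm+\tilde O(\delta^2).$$
By (5.1), $J_w$ is affine up to $O(\delta^2Y^2)$, which handles the first integral. In the second we use $J_w=1+O(\delta Y)$.

Finally, $G(\sigma_w)=G+g_\sigma(w)+O(\delta^2)$. The two indicators differ only where $|G(\sigma_w)|\le C\delta^2$. That set is carried, with bounded Jacobian, to marked segments of $Q+w$ of total measure $\tilde O(\delta^2)$. ∎

## 6. Isolating a triple tangency

Formula (5.3) is a superposition of step functions of $w$ with normals $g_\sigma$. We now find a table in which one normal direction comes from a single trajectory. In this section all marked gaps are zero.

### 6.1 Separation of gap gradients

**Lemma 5.** *For a residual set of tables, the following hold.*

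1. *No trajectory passes three times through a point of $S$ at which it is tangent.*
2. *For all $y$ outside a countable set, the trajectory tangent at $y$ has no other tangency and never returns to $y$. Moreover, it passes through no point $y'\neq y$ whose tangent trajectory passes through $y$.*

*Proof.* Consider finitely many finite pieces of trajectories, regarding every contact with a scatterer as a vertex. Let $\beta^1,\dots,\beta^k\in S$ be the distinct vertices. No edge joins two translates of the same vertex. Such an edge would be tangent at both ends, and its translates would form a free line.

A reflection at a vertex gives the relation $e^{2i\beta}=\xi\xi'/|\xi\xi'|$, where $\xi,\xi'$ point to the neighboring vertices. A tangent edge $\xi$ gives $e^{2i\beta}=-\xi^2/|\xi|^2$. Call the configuration *closed* if every vertex carries a relation.

The pairs $(\beta^a,q(\beta^a))$ are coordinates on the space of $k$-fold 1-jets of $Q$. One relation at each vertex expresses the normals locally through the positions, so it defines a submanifold of codimension $k$. There are countably many combinatorial types. By Thom's multijet transversality theorem, a generic table has only countably many closed configurations. Each situation excluded in (2) yields a closed configuration containing $y$, so (2) follows.

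For (1), take the piece between the first and last of the three visits. It is closed, and the repeated vertex carries two relations. They are either two tangency relations with distinct neighbors, or a tangency relation and a transversal reflection.

Their compatibility is an analytic condition on the positions. It is nontrivial: as a function of the repeated vertex, one relation has an angular singularity at a neighbor that does not occur in the other. These configurations therefore lie in countably many submanifolds of codimension larger than $k$, which a generic table avoids. ∎

**Lemma 6.** *Let $Q$ be as in Lemma 5 and let $y_*$ satisfy (2). There are neighborhoods $\mathcal N$ of $Q$ and $I$ of $y_*$ with the following property. If $\sigma,\sigma'$ are marked segments of a table in $\mathcal N$, with feet $y\ne y'$ and $y'\in I$, then $g_\sigma$ and $g_{\sigma'}$ are linearly independent.*

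*Proof.* In $Q$, every $g_\sigma$ has a nonzero component at its foot. Indeed, at most one listed collision occurs there, and by Lemma 2 it cannot cancel $-v(y)$.

Suppose the claim fails along a sequence of shrinking neighborhoods. Compactness gives limit segments in $Q$ with proportional nonzero gradients. Each passes through the foot of the other, so both feet equal $y_*$.

Choose $k_1$ so that always $\sum_{|k|>k_1}|a_k|<1/4$. The limit trajectory does not return to $y_*$. Hence, far along the sequence, neither segment has a collision at $y$ or $y'$ with $|k|\le k_1$. The coefficients of $(v(y),v(y'))$ in the two gradients are then within $1/4$ of $(-1,0)$ and $(0,-1)$. So the gradients are independent, a contradiction. ∎

### 6.2 Existence of a triple tangency

A shortest segment between two scatterers gives a period-two orbit $P$ without tangencies. Let $x_P$ be one of its collision states, so that $\iota x_P=x_P$. Let $V$ be a short local unstable manifold of $x_P$.

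**Lemma 7.** *Arbitrarily close to $Q$ there is a table $Q_*\in\mathcal N$ with a trajectory $\sigma_*$ such that:*

1. *$\sigma_*$ is asymptotic to $P$ in both time directions;*
2. *it has exactly three tangencies, at distinct points $y_-,y_0,y_+\in I$ in this order, with collisions between them, and it visits these points at no other time;*
3. *along the trajectories tangent near $y_0$, the gaps at $y_-$ and $y_+$ have derivatives of opposite signs.*

*Proof.* By (3.3), there is $j_0$ such that $|d\beta_j|\ge2|dy|$ in every fan for $j>j_0$. We may choose $y_*$ and shrink $I$ so that $\bar I$ avoids the collision points of $P$. We also arrange that the first $j_0$ collisions of both fans over $I$ are transversal, depend smoothly on $y$, and stay away from $\bar I$. The proof of Lemma 3 then shows that
$$|\{y\in I:|\beta_j-y|\le\rho\}|\le C\rho\qquad\text{for all }j\geq 1.$$

*Safe orbits.* Fix $r\ge2$. Take $\gamma$ small, $\delta=\gamma^{r+1}$ and $N=\lceil C|\log\gamma|\rceil$. Choose $y_-,y_0,y_+$ independently and uniformly in $I$. Consider seven families: the curve $V$, and the six tangent fans over the $\delta$-neighborhoods of the three points.

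Call an orbit in one of these families *safe* if, during $N+1$ collisions, the following quantities are at least $\gamma$: its gaps other than the initial one, the numbers $\cos\varphi_j$, and the distances from $\beta_j$ to the three points.

By Lemma 3 and the preceding estimate, the expected unsafe proportion is $O(N\gamma)$. So we can fix three $\gamma$-separated points for which at least $9/10$ of each family is safe.

*Joining them.* Partition $M$ into squares of side comparable to $\delta$, symmetrically under $\iota$. Apply (F3) to Lipschitz approximations of indicators. If the constant in $N$ is large, the $N$th and $(N+1)$st collisions of each family fall in each square with probability at most $1.1$ times its $\mu$-measure.

The squares reached by safe orbits thus have total measure greater than $1/2$. Hence any two families contain safe orbits whose endpoints satisfy $|x-\iota x'|\le C\delta$. Either orbit may be taken to have length $N$ or $N+1$.

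Joining such orbits to reversed ones gives a pseudo-orbit that leaves $P$, passes the three tangencies in order, and returns to $P$. It satisfies $\sup_j|F_j|\le C\delta$. By (3.2) and the inverse function theorem, there is an exact segment within $C\delta$ of it. Its tails remain near $P$, so they converge to $P$. It has three gaps of size $O(\delta)$, and all its other gaps are at least $\gamma/2$.

*Closing the gaps.* Add to $Q$ three plateau functions of height $O(\delta)$, supported within $\gamma/2$ of the three points, so that these gaps become zero. This changes no collision of the segment, and it changes $Q$ by $O(\gamma)$ in $C^r$. Rename the three feet $y_-,y_0,y_+$. Since $r$ and $\gamma$ are arbitrary, (1) and (2) follow.

By (3.3) and (3.4), the derivative of the gap at $y_+$ changes sign when we change the parity of the number of collisions between $y_0$ and $y_+$. That parity was free, so (3) can be arranged. ∎

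### 6.3 Choice of the parameter space

Call a marked segment of $Q_*$ *special* if it is a piece of $\sigma_*$ or its reversal, is marked at $y_0$, and lists both $y_-$ and $y_+$ as collisions. Since $b=0$ at those two collisions, all special segments have the same gradient $g_*$. By Lemma 2, it has nonzero components at all three points.

No other marked segment has its gradient in $\mathbb Rg_*$. If its foot is not $y_0$, this is Lemma 6. If its foot is $y_0$, its gradient has a component at $y_0$ but lacks one at $y_-$ or $y_+$.

By Lemma 7(3), no nearby trajectory tangent near $y_0$ meets both outer scatterers, apart from $\sigma_*$ itself. So the non-special segments form a compact set. We can therefore choose a finite-dimensional space $\mathcal V$ such that
$$\big\|g_\sigma|_{\mathcal V\cap\ker g_*}\big\|\ge c>0\quad\text{for all non-special }\sigma. \tag{6.1}$$
We include in $\mathcal V$ functions $v_-,v_0,v_+$ equal to $1$ near $y_-,y_0,y_+$ respectively. Their supports are disjoint and avoid the closure of the set of transversal collision points of $\sigma_*$.

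## 7. Proof of Theorem 1

We use Sternberg's normal form for a smooth area-preserving saddle [18]. Near $x_P$ there are smooth coordinates in which
$$T^2(X_1,X_2)=\big(\Lambda(X_1X_2)X_1,\ X_2/\Lambda(X_1X_2)\big),\qquad\Lambda_0:=\Lambda(0)>1. \tag{7.1}$$
After rescaling, take $V=\{(s,0):|s|\le3\}$.

Fix $\eta\in(0,1/4)$. For large $R$, choose an integer $n$ and scales
$$\varepsilon=\Lambda_0^{-n}\asymp R^{-3/2-\eta},\qquad h=\varepsilon^2/R,\qquad\delta=hR^{1/8},\qquad N=\lceil C\log R\rceil,$$
with $C$ large.

### 7.1 Roughness of the total displacement

By (F3), the series $U(s)=\sum_{j\ge0}A(T^j(s,0))$, computed in $Q_*$, converges as a distribution. Fix a nonzero real $\chi\in C_c^\infty(-1/8,1/8)$.

**Lemma 8.** *There are arbitrarily large $R_1$ with $\int_{R_1}^{2R_1}|\widehat{\chi U}|^2\ge R_1^{-\eta/2}$.*

*Proof.* Otherwise $\chi U\in L^2$, so $U$ is integrable on some subarc $V'$. By (F2), there is $\epsilon_0>0$ such that, for every $k$, half of $V'$ is covered by preimages $J$ of homogeneous components of $T^kV'$ of length at least $\epsilon_0$.

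On each such $J$, the sum $S_k=\sum_{j<k}A\circ T^j$ is constant. Pull back a smooth probability density of bounded Lipschitz norm from $T^kJ$. This gives a density $f_J\le C/|J|$, and (F3) gives $\langle U,f_J\rangle=S_k|_J+O(1)$. Hence
$$\sum_J|J|\,\big|S_k|_J\big|\le C\|U\|_{L^1(V')}+C$$
for all $k$. This contradicts (F4). ∎

### 7.2 Coordinates near the triple tangency

Let $Q_\omega=Q_*+\omega_-v_-+\omega_0v_0+\omega_+v_+$. Consider trajectories close to $\sigma_*$ between $y_-$ and $y_+$, ignoring the three tangent contacts. They do not depend on $\omega$. If $G_-,G_0,G_+$ are their gaps in $Q_*$, then their gaps in $Q_\omega$ are $G_i-\omega_i$.

By (3.3) and (3.4), any two of the $G_i$ are local coordinates. Write $G_0=\Gamma(G_-,G_+)$. By Lemma 7(3), the partial derivatives $\kappa_\pm$ of $\Gamma$ at $0$ have a common sign $\mathfrak s$.

A trajectory hits both outer scatterers when $d_\pm:=\omega_\pm-G_\pm>0$. Put $r_\pm=(|\kappa_\pm|d_\pm)^{1/2}$. The depth $d_+$ vanishes to exactly second order in the grazing angle. So the line reflected near $y_+$ is a smooth function of $(\omega_-,\omega_+,r_-,r_+)$, and it extends smoothly to negative $r_\pm$. At the origin its $r_-$-derivative vanishes, and its $r_+$-derivative is a nonzero rotation about the point of tangency.

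Follow the reflected trajectory to a fixed collision at which $\sigma_*$ lies on the stable axis of (7.1). Let $u_+$ be its coordinate $X_1$ there. Define $u_-$ in the same way from the reversed trajectory. Then
$$u=B(\omega_-,\omega_+)+Er+\text{second-order terms},$$
with $E$ diagonal.

The matrix $E$ is invertible because a rotation about a point expands, by (3.3), and so is not tangent to the stable manifold. The matrix $B$ is invertible because a vector in its kernel gives a bounded solution of $H\,d\theta=0$ along $\sigma_*$.

Choose $t_0>0$ with $\|E\|\sqrt{2t_0}\le1/4$. For $z\in[-\frac12,\frac12]^2$ and $t\in[0,t_0]$, let $Q_{z,t}$ be the table $Q_\omega$ with
$$(\omega_-,\omega_+)=\varepsilon B^{-1}z,\qquad\omega_0=\Gamma(\omega_-,\omega_+)-\mathfrak s\varepsilon^2t .$$
Set $r=\varepsilon x$ and $u=\varepsilon s$, and let $G=G_0-\omega_0$ be the central gap. For bounded $x$, and with a constant $c_1>0$,
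$$G=\mathfrak s\varepsilon^2(t-|x|^2)+O(\varepsilon^3),\qquad dm=(c_1+O(\varepsilon))\,\varepsilon^4x_-x_+\,dx,\qquad s=z+Ex+O(\varepsilon). \tag{7.2}$$
The last estimate holds in $C^1$.

### 7.3 Removing all other orbits

Use linear coordinates $w=(w_1,w')$ on $\mathcal V$, with $w_1=g_*(w)$ and $w'\in\ker g_*$.

Let $k$ be the 40th derivative of a narrow smooth bump function, so that $\hat k\ne0$ on $\pm[1,2]$. Put $K(a)=\int_{-a}^\infty k$. Then $K$ has compact support, and $\hat K\ne0$ on $\pm[1,2]$.

Let $\psi_\delta(w')$ be the rescaling by $\delta$ of a fixed smooth probability density supported in $|w'|\le1/2$. Define
$$Z(w)=h^{-1}k(w_1/h)\,\psi_\delta(w').$$
Number the orbits of Section 7.2 so that their collisions near $y_-$ and $y_+$ have indices $0$ and $L$.

**Lemma 9.** *Uniformly in $z$ and $t$,*
$$\int Z(w)\,\mathcal D(Q_{z,t}+w)\,dw=4\sum_{\substack{a\le0,\ b\ge L-1\\ b-a<N}}\ \int_{x_\pm>0}K(G/h)\,A_aA_b\,dm+\tilde O(\delta^2). \tag{7.3}$$

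*Proof.* Truncate $\mathcal D$ at $N$ by (F1) and apply Proposition 4. The affine terms integrate to zero.

By compactness and (6.1), for large $R$ each marked segment in (5.3) is of one of two kinds. Either it follows $\sigma_*$ or its reversal, is marked near $y_0$ and collides near both $y_\pm$, or its gradient $g=(g_1,g')$ satisfies $|g'|\ge c/2$.

For the second kind, the integral of $\mathbf 1\{G+g(w)>0\}$ against $\psi_\delta$ is a smooth function of $w_1$ whose 40th derivative is $O(\delta^{-40})$. Its integral against $h^{-1}k(w_1/h)$ is therefore $O((h/\delta)^{40})=O(\delta)$. The marked segments have total measure $\tilde O(\delta)$, so this kind contributes $\tilde O(\delta^2)$.

For the first kind, the common sign of $\kappa_\pm$ and the bound $|G|=O(\delta)$ force $d_\pm=O(\varepsilon^2)$. These segments have measure $\tilde O(\varepsilon^2\delta)$, and $g=g_*+O(\varepsilon)$ by Lemma 2. Hence
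$$\int Z(w)\mathbf 1\{G+g(w)>0\}\,dw=K(G/h)+O(\varepsilon\delta/h).$$
The resulting error is $\tilde O(\varepsilon^3\delta^2/h)=\tilde O(\varepsilon R\,\delta^2)$, and $\varepsilon R\le1$.

Reversal preserves $m$, the gap and the product $A_aA_b$. Together with the factor $2$ in $\mathcal D$, this gives the factor $4$. ∎

### 7.4 Separating the past from the future

Let $U_N$ be the sum defining $U$, restricted to $j\le N/3$.

**Lemma 10.** *There are constants $c_2\ne0$ and $c_\pm$ such that the main term of (7.3) equals $c_2\varepsilon^4\Phi(z,t)+\tilde O(\varepsilon^5)$, where*
$$\Phi(z,t)=\int_{x_\pm>0}\Psi(z+Ex)\,x_-x_+\,K\big(\mathfrak sR(t-|x|^2)\big)\,dx,$$
$$\Psi(s)=(U_N(s_-)+c_-)(U_N(s_+)+c_+).$$

*Proof.* Let $W(s)$ be the weight $x_-x_+\mathbf 1\{x_\pm>0\}K(\mathfrak sR(t-|x|^2))$, evaluated at $x=E^{-1}(s-z)$. It is bounded and has Lipschitz constant $O(R)$. It is supported in a subset of $[-1,1]^2$ whose $1/R$-neighborhood has area $O(1/R)$. By (7.2), we may replace $K(G/h)\,dm$ by a constant multiple of $\varepsilon^4W(s)\,ds$, with error $O(\varepsilon^5)$ in total variation.

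Let $\xi_\pm(s)$ be the states reached by the forward and reversed trajectories after $n$ further iterations of (7.1). Up to these states, the lists do not depend on $s$. Each period near $P$ has zero total displacement. By (7.1),
$$\xi_\pm(s)=(s_\pm,0)+O(\varepsilon_1)\quad\text{in }C^2([-3,3]^2),\qquad\varepsilon_1=n\varepsilon .$$

*Continuing one half.* Let $\mathcal G\subset(-2,2)$ consist of the points of $V$ whose first $N$ flights in $Q_*$ have all gaps larger than $C\varepsilon_1$ and $Y<1/(C\varepsilon_1)$. By Lemma 3,
$$|(-2,2)\setminus\mathcal G|=\tilde O(\varepsilon),\qquad\varepsilon_1\int_{\mathcal G}Y=\tilde O(\varepsilon).$$

For fixed $s'_-$, the curve $\xi_+(s_-',\cdot)$ is a graph $\theta_{-1}=f(\theta_0)$ with $|f'|<1$. It is $O(\varepsilon_1)$-close to $V$ in $C^2$. Using this graph as the initial boundary condition adds $b_0f'$ to $H_{00}$, which preserves diagonal dominance.

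The proof of Lemma 1 therefore continues the orbit of any $s_+\in\mathcal G$ to a real orbit of $Q_{z,t}$ that starts on this curve and has the same list and final direction. Its parameter $\Xi_+(s_+,s_-')$ is injective in $s_+$. By (5.1), it satisfies
$$\Xi_+-s_+=O(\varepsilon_1),\qquad\partial_{s_-'}\Xi_+=O(\varepsilon_1),\qquad\partial_{s_+}\Xi_+=1+O(\varepsilon_1Y).$$
Define $\Xi_-$ in the same way.

*Continuing both halves.* For $s\in\mathcal G^2$, the contraction principle solves
$$s_+'=\Xi_+(s_+,s_-'),\qquad s_-'=\Xi_-(s_-,s_+').$$
The solution $s'=\Theta(s)$ is injective in $s$. It satisfies $|\Theta-\mathrm{id}|=O(\varepsilon_1)$ and $\int_{\mathcal G^2}|\det d\Theta-1|=\tilde O(\varepsilon)$. Consequently its image covers $[-1,1]^2$ up to measure $\tilde O(\varepsilon)$, and $\int|W\circ\Theta-W|=\tilde O(\varepsilon)$.

Changing variables by $\Theta$ replaces the displacements after $\xi_\pm$ by $\pm A(T^j(s_\pm,0))$, computed in $Q_*$. The total error is $\tilde O(\varepsilon^5)$.

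After this replacement, (F3) shows that terms with $j>N/3$ on either side contribute $O(N^2R\,\vartheta^{N/3})$, which is negligible. All pairs with both indices at most $N/3$ occur in (7.3), if the constant in $N$ is large. These terms, with the earlier flights, sum to $-\Psi$. ∎

### 7.5 A lower bound for the circular means

The function $\Phi$ averages $\Psi$ over arcs of ellipses. The normals to these arcs fill a whole quadrant, so every ratio of past and future frequencies is detected.

**Lemma 11.** *For arbitrarily large $R$, $\ \sup_{z,t}|\Phi(z,t)|\ge cR^{-3/2-\eta/2}$.*

*Proof.* Fix a small $a>0$. Let $\mathcal B$ be the box $|\zeta_\pm|\in[a,2a]$, with signs chosen so that $-E\zeta$ has positive entries. Take $R=R_1/a$, with $R_1$ from Lemma 8. Put $\chi_2=\chi\otimes\chi$, and set $\Psi=0$ outside $[-1,1]^2$.

The constants $c_\pm$ and the difference $U-U_N$ contribute negligibly at frequencies of order $R$. Since $U$ is real, Lemma 8 gives
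$$\|\widehat{\chi_2\Psi}\|_{L^2(R\mathcal B)}\ge cR^{-\eta/2}. \tag{7.4}$$

Choose $\chi_1\in C_c^\infty(0,t_0)$ equal to $1$ near all values $|E\zeta|^2/(4\nu^2)$ with $\zeta\in\mathcal B$ and $\nu\in[1,2]$. Define
$$I_\nu(z)=\int\Phi(z,t)\chi_1(t)e^{i\nu Rt}dt=\frac1R\int_{x_\pm>0}\Psi(z+Ex)\,x_-x_+\tilde\chi(|x|^2)\,e^{i\nu R|x|^2}dx,$$
where
$$\tilde\chi(t)=\int K(\mathfrak sp)\,\chi_1(t+p/R)\,e^{i\nu p}dp .$$
The function $\tilde\chi$ equals $\hat K(-\mathfrak s\nu)\chi_1$ up to $O(1/R)$ in $C^\infty$, and this multiple is nonzero.

Thus $\Psi\mapsto I_\nu$ is a Fourier multiplier. At frequency $R\zeta$, with $\zeta$ near $\mathcal B$, its phase has the single critical point $x=-E\zeta/(2\nu)$, which lies inside the quadrant. Near the axes, two integrations by parts bound the $x$-integral by $O(R^{-2})$. Stationary phase gives the symbol
$$R^{-2}e^{-iR|E\zeta|^2/(4\nu)}\big(a_\nu(\zeta)+O(1/R)\big),$$
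where $a_\nu$ is smooth and bounded away from zero.

Let $\pi(\zeta)$ be a smooth cutoff, equal to $1$ near $\mathcal B$ and supported where this expansion holds. Let $\Pi$ be the multiplier with symbol $\pi$ at frequency $R\zeta$. Let $\Omega$ be the multiplier with symbol
$$R^2e^{iR|E\zeta|^2/(4\nu)}\,\pi(\zeta)/a_\nu(\zeta).$$
Then $\|\Omega\|\le CR^2$. Since $|\Psi|\le CN^2$, we also have $\Omega I_\nu=\Pi\Psi+O(N^2/R)$ in $L^2$.

By nonstationary phase, the kernel of $\Omega$ has $L^1$ norm $O(R^{-\infty})$ outside the disc of radius $1/4$. Hence
$$\|\chi_2\Pi\Psi\|_{L^2}\le CR^2\|I_\nu\|_{L^2([-1/2,1/2]^2)}+O(N^2/R).$$
On $R\mathcal B$, the Fourier transforms of $\chi_2\Pi\Psi$ and $\chi_2\Psi$ differ by $O(R^{-\infty})$. So (7.4) yields
$$\|I_\nu\|_{L^2([-1/2,1/2]^2)}\ge cR^{-2-\eta/2}\qquad\text{for all }\nu\in[1,2].$$
Plancherel's theorem in $t$ now gives
$$\sup|\Phi|^2\ge cR\int_1^2\|I_\nu\|^2_{L^2([-1/2,1/2]^2)}\,d\nu\ge cR^{-3-\eta}.\qquad∎$$

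### 7.6 Completion of the proof

By Lemmas 5–7, tables $Q_*$ as above are dense, and neither $Q_*$ nor $\mathcal V$ depends on $e$.

We have $\varepsilon^4R^{-3/2-\eta/2}=h^2R^{(1-\eta)/2}$. This exceeds both $\varepsilon^5$ and $\delta^2=h^2R^{1/4}$ by a positive power of $R$. Lemmas 9–11 therefore provide tables $Q_{z,t}\to Q_*$, along a sequence $R\to\infty$, with
$$\Big|\int Z(w)\,\mathcal D(Q_{z,t}+w)\,dw\Big|\ge c\,h^2R^{(1-\eta)/2}.$$

Suppose $D_e$, and hence $\mathcal D$, were $C^{1+\alpha}$ near $Q_*$ in $Q_*+\mathcal V$, with $\alpha\le1$. Taylor's formula in $w_1$ would bound the left side by $Ch^{1+\alpha}$. Since $h\asymp R^{-4-2\eta}$, this forces
$$(1-\alpha)(4+2\eta)\ge(1-\eta)/2 .$$
Letting $\eta\to0$ gives $\alpha\le7/8$. ∎

## 8. Proof of Theorem 2

Fix a rational $\alpha\in(7/8,1)$, a rational interval $J$ and an integer $k$. Let $\mathcal A$ be the set of families $c$ for which all second differences of $D_e\circ c$ in $J$, with step $r$, are at most $k|r|^{1+\alpha}$ in absolute value. It is closed because $D_e$ is continuous. By Baire's theorem, it suffices to show that $\mathcal A$ has empty interior.

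Suppose $c$ is an interior point, and let $s_0$ lie in the interior of $J$. After adding a small function independent of $s$, we may assume that $c(s_0)$ is a table $Q_*$ from Theorem 1. Put $f(s,w)=D_e(c(s)+w)$ for $w\in\mathcal V$.

The families $c(s)+w+(s-s_0)v$ lie in $\mathcal A$ for small $w,v\in\mathcal V$. So near $(s_0,0)$, the second differences of $f$ with step $r(1,v)$ are uniformly $O(|r|^{1+\alpha})$.

Let $\mathsf a$ and $\mathsf b$ be the translations by $r(1,v)$ and $r(1,0)$. Every term in the expansion of
$$(\mathsf a\mathsf b^{-1}-1)^3=\mathsf b^{-3}\big((\mathsf a-1)-(\mathsf b-1)\big)^3$$
contains $(\mathsf a-1)^2$ or $(\mathsf b-1)^2$. Hence the third differences of the continuous function $f(s_0,\cdot)$, with step $w$, are $O(|w|^{1+\alpha})$ near $0$. By the finite-difference characterization of Hölder spaces, this function is $C^{1+\alpha}$ near $0$. That contradicts Theorem 1. ∎

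## 9. Discussion and conclusion

The diffusion coefficient of the finite-horizon Lorentz gas fails to be $C^2$ near every table, even though the scatterers and their deformations are $C^\infty$. This establishes the non-smoothness that [7] left open. The roughness comes from the product of the total past and future displacements, integrated over grazing orbits.

Three questions are not settled here.

1. We do not claim that $7/8$ is optimal. The proof uses only the orbits near one triple tangency. Heuristically, square-root cancellation over all grazing orbits suggests the exponent $1/2$.
2. The theorems say nothing about the existence of the first derivative.
3. Section 6 uses localized changes of shape. It does not cover a prescribed family, such as discs of varying radius.
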